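\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\def\E{{\sf E}}
\def\Q{{\sf Q}}
\def\eps{\varepsilon}
\def\one{{\bf 1}}
\def\proofend{\hfill$\square$\medskip}
\def\Proof{\medskip\noindent{\bf Proof. }}
\renewcommand{\Pr}{{\sf P}}

\title{The cover time from a prescribed vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kahn, Kim, Lov\'asz and Vu approximated the cover time of a graph, from
the worst starting vertex, within a factor $O((\ln\ln n)^2)$ in
deterministic polynomial time. Ding, Lee and Peres reduced the factor
to a constant. The cover time $C(x)$ from a prescribed vertex $x$ can
be polynomially smaller, and the best factor known for it was
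$O(\ln n)$. We show that, for every fixed $\eps>0$, $C(x)$ can be
approximated within a factor $1+\eps$ in deterministic polynomial time,
for every weighted graph and every $x$.

For Markov chains that need not be reversible, we give an easily
computed parameter $M(x)$ with $M(x)/8\le C(x)\le(12\ln n+22)M(x)$.
\end{abstract}

\section{Introduction}

Let $G$ be a connected graph with vertex set $V$, $|V|=n\ge2$, and
positive rational edge weights. Loops are allowed, so the random walk
on $G$ is a general reversible Markov chain. For $x\in V$ and
$S\subseteq V$, let $C(x,S)$ be the expected time that the walk started
at $x$ needs to visit all of $S$. Put $C(x)=C(x,V)$ and
$C=\max_xC(x)$. We write $H(u,v)$ for the hitting time from $u$ to $v$
and $\kappa(u,v)=H(u,v)+H(v,u)$ for the commute time. Standard facts
about these quantities can be found in \cite{AF}.

Hitting times solve linear equations, but computing $C(x)$ or $C$
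exactly is \#P-hard \cite{Agh}. We study the following problem,
considered in \cite{AF} for $C$ and in \cite{FR} for $C(x)$.

\smallskip
\noindent{\bf Question.} {\it How closely can a deterministic
polynomial time algorithm approximate the cover time?}
\smallskip

Matthews' bound \cite{Mat} approximates $C$ within a factor $O(\ln n)$.
Kahn, Kim, Lov\'asz and Vu \cite{KKLV} considered
$M=\max_S(\ln|S|\cdot\min_{u\ne v\in S}\kappa(u,v))$, computed it
within a factor 2, and proved the following, where $B$ is the blanket
time.

\begin{theo}[Kahn, Kim, Lov\'asz and Vu]\label{OLD}
$\ \frac12M\le C\le B\le10^5M(\ln\ln n)^2$.
\end{theo}

Ding, Lee and Peres \cite{DLP} replaced $M$ by the squared expected
maximum of the Gaussian free field, and $(\ln\ln n)^2$ by a constant.
By the work of Ding \cite{Ding} and Zhai \cite{Zhai}, their estimate is
asymptotically exact when all hitting times are $o(C)$. In that case
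Meka's algorithm \cite{Meka} gives $C$ within a factor $1+\eps$.

These results concern the worst starting vertex. Feige and Rabinovich
\cite{FR} showed that $C/C(x)$ can be of order $n^{3/2}/\sqrt{\ln n}$
even without weights, so an estimate of $C(x)$ with error $\eps C$ may
carry no information. They approximated $C(x)$ within $O(\ln^4n)$.
Chlamtac and Feige \cite{CF} showed that a factor $\alpha$ for $C$
yields a factor $O(\alpha\ln n)$ for $C(x)$. With \cite{DLP} this gives
$O(\ln n)$, the best bound that we know of. Their reduction would give
nothing better even if $C$ were known exactly. For trees, Feige and
Zeitouni \cite{FZ} have a fully polynomial approximation scheme.

Our main result replaces the factor for the cover time in Theorem
\ref{OLD} by $1+\eps$, and does so for each starting vertex separately.

\begin{theo}\label{MAIN}
For every $\eps>0$ there is a deterministic algorithm, polynomial in
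the length of its input, which given a weighted graph $G$, a vertex $x$
and a set $S\subseteq V$ computes a number $M_\eps(x,S)$ with
\[
(1-\eps)M_\eps(x,S)\le C(x,S)\le(1+\eps)M_\eps(x,S).
\]
\end{theo}

In particular $\min_xC(x)$, $\max_xC(x)$ and the cover time from any
given initial distribution can be approximated within a factor
$1+\eps$.

The results of \cite{FR,CF} are for reversible chains. We can match
their best factor without this assumption, by an elementary argument.

\begin{theo}\label{DIRECTED}
For every irreducible Markov chain on $n$ states and every state $x$,
a number $M(x)$ with
\[
\tfrac18M(x)\le C(x)\le(12\ln n+22)M(x)
\]
can be computed from the hitting times in deterministic polynomial
time.
\end{theo}

Like the algorithms of \cite{FR,CF}, ours puts the vertices in a linear
order and covers them interval by interval. While the walk works on one
interval, it may run ahead and cover later ones for free. This can
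happen on many scales at once, and it must be accounted for exactly to
first order. We choose each interval so that the only thing worth
remembering about such a run is the farthest vertex reached. The cover
time then satisfies a recursion with polynomially many states, up to an
error which at each step is a small fraction of the time spent in that
step.

Section \ref{ALG} describes the algorithm and derives Theorem
\ref{MAIN} from two estimates, one for a single block of vertices and
one for a step of the recursion. Section \ref{FORMULAS} collects
formulas for local times. The step estimate is proved in Section
\ref{STEPSEC} and the block estimate in Section \ref{BLOCKSEC}. Section
\ref{NONREV} proves Theorem \ref{DIRECTED}, and Section \ref{SHARP}
discusses sharpness. Throughout, $K$ and $c$ are positive absolute
constants which may change from line to line.

\section{Approximating $C(x,S)$}\label{ALG}

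Scale the weights $c_{uv}$ so that the numbers $\pi_u=\sum_vc_{uv}$ add
up to 1. We use the continuous time walk $X_t$ which jumps from $u$ to
$v$ at rate $c_{uv}/\pi_u$. It has the same expected hitting and cover
times as the discrete walk, and $\kappa$ is its effective resistance.
Let $T_v$ be the time of the first visit to $v$, and put
$T_S=\min_{v\in S}T_v$ and $\tau_S=\max_{v\in S}T_v$, with
$\tau_\emptyset=0$. The {\it local time} $L_v(t)$ is the time spent at
$v$ up to time $t$, divided by $\pi_v$.

\smallskip
\noindent{\bf Definition.} A {\it counter rule} on $W\subseteq V$
consists of vertices $z_1,\dots,z_N\in W$, positive integers
$k_1,\dots,k_N$ and a rational $h>0$. Counter $i$ ticks at the points
of a Poisson process of rate $1/h$ in the local time at $z_i$. These
processes are independent of each other and of the walk. The rule stops
at the first time $\sigma$ when, for every $i$, counter $i$ has ticked
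at least $k_i$ times. Its {\it size} is $\prod_i(k_i+1)$.

\begin{prop}[Block estimate]\label{BLOCK}
Fix $\theta>0$. Given $G$, a nonempty set $W$ and a positive rational
$\Gamma\ge\max_{z\in W}C(z,W)$, one can find in deterministic
polynomial time a counter rule on $W$, of size bounded in terms of
$\theta$, such that
\[
\E_y|\sigma-\tau_W|\le\theta\Gamma\qquad\mbox{for all }y\in V.
\]
\end{prop}

The walk together with the counters is a Markov chain of polynomial
size, so $\E_y\sigma$ can be computed exactly.

Let $f(v)=-\sum_u\pi_uH(u,v)$. By the cycle identity of Coppersmith,
Tetali and Winkler \cite{CTW} (see also \cite[Section 3]{KKLV}),
\begin{equation}\label{POT}
H(v,u)=H(u,v)+f(v)-f(u).
\end{equation}
We may assume that $x\notin S$. Label the vertices of $S$ by
$1,\dots,p$ so that $f$ is nondecreasing, and write
$[k,p]=\{k,\dots,p\}$. We shall approximate $C(y,[k,p])$ for all
$k\le p$ and all vertices $y\ne k$. Fix such a pair $(y,k)$, add a
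constant to $f$ so that $f(k)=0$, and for $t\ge0$ put
\[
W(t)=\{u\in[k,p]:f(u)\le t\},\qquad a(t)=C(y,W(t)).
\]
The function $a$ is nondecreasing, and $a(0)\ge H(y,k)\ge1$.

\begin{lemma}\label{FORWARD}
If $k\le u\le v\le p$, then $H(u,v)\le a(f(v))$. If $z\in W(t)$, then
$C(z,W(t))\le t+2a(t)$.
\end{lemma}

\Proof After the walk from $y$ reaches one of $u,v$, it needs expected
time at least $\min(H(u,v),H(v,u))=H(u,v)$ to reach the other. This
proves the first claim. By stopping at $T_{W(t)}$ we see that some
$z'\in W(t)$ has $C(z',W(t))\le a(t)$. The first claim and (\ref{POT})
give $H(z,z')\le t+a(t)$. \proofend

Let $1/\gamma$ be a large integer and $\delta=\gamma^5$. Suppose that a
number $R$ satisfies
\begin{equation}\label{DILUTE}
a(t)\le8\delta t\qquad\mbox{for all }t\ge R.
\end{equation}
For $t\le2R$, Lemma \ref{FORWARD} allows us to apply Proposition
\ref{BLOCK} to $W(t)$ with $\Gamma=3R$ and $\theta=\gamma\delta/3$.
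The expected stopping time of the rule then estimates $a(t)$ with error
at most $\gamma\delta R$.

\smallskip
\noindent{\bf Algorithm.} For each pair $(y,k)$ do the following.
\begin{enumerate}
\item Start with $R=\delta^{-1}\sum_uH(y,u)$, which satisfies
(\ref{DILUTE}). As long as the estimate of $a(R)$ is at most
$3\delta R$, halve $R$.
\item Among $r=(1+i\gamma)R$, $0\le i<1/\gamma$, choose one that
minimizes the estimate of $a(r+\gamma R)-a(r)$. Put
\[
W=W(r),\qquad W^+=W(r+\gamma R),\qquad A=[k,p]\setminus W^+,
\]
and let $\sigma$ be the counter rule found for $W$.
\item For the walk from $y$, let $l$ be the largest vertex of $A$
visited by time $\sigma$ ($l=0$ if there is none), and let
$k'=1+\max(l,\max W^+)$. Compute $\E_y\sigma$ and the joint law of
$(X_\sigma,k')$.
\end{enumerate}
Then solve the recursion
\begin{equation}\label{REC}
\widehat C(y,k)=\E_y\bigl[\sigma+\widehat C(X_\sigma,k')\bigr],\qquad
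\widehat C(y,p+1)=0,
\end{equation}
and output $M_\eps(x,S)=\widehat C(x,1)$.
\smallskip

We halve $R$ only when $a(R)\le4\delta R$, so (\ref{DILUTE}) is
preserved. It forces $R\ge1/(8\delta)$, so the number of halvings is
polynomial. Step 3 is an absorption problem for a chain whose states
record the position, the counters and the current value of $l$. Since
$k'>k$ and $X_\sigma\in W$ differs from $k'$, the recursion (\ref{REC})
is a triangular linear system with at most $n^2$ unknowns, and its
coefficients have polynomial length. So the running time is polynomial
for fixed $\gamma$.

At the end of Step 1 we have $2\delta R\le a(R)\le a(2R)\le16\delta R$.
One of the increments in Step 2 is therefore at most
$16\gamma\delta R$, and the chosen one is at most $20\gamma\delta R$.
Hence
\begin{equation}\label{STAGE}
a(r)\le16\delta R,\qquad\E_y\sigma\ge\delta R,\qquad
\E_y|\sigma-\tau_{W^+}|\le21\gamma\delta R.
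\end{equation}

\begin{prop}[Step estimate]\label{STEP}
If $\gamma$ is smaller than an absolute constant, then
\[
\Bigl|\,C(y,[k,p])-\E_y\bigl[\sigma+C(X_\sigma,[k',p])\bigr]\Bigr|
\le K\gamma\,\E_y\sigma.
\]
\end{prop}

\noindent{\bf Proof of Theorem \ref{MAIN}.} Choose $\gamma$ with
$K\gamma\le\eps$. By Proposition \ref{STEP}, (\ref{REC}) and downward
induction on $k$,
\[
|C(y,[k,p])-\widehat C(y,k)|\le
\eps\,\E_y\sigma+\eps\,\E_y\widehat C(X_\sigma,k')
=\eps\,\widehat C(y,k).
\]
Take $(y,k)=(x,1)$. \proofend

\section{Formulas for local times}\label{FORMULAS}

Let $\Delta\phi(u)=\sum_vc_{uv}(\phi(u)-\phi(v))$. For every function
$\phi$ on $V$,
\begin{equation}\label{MART}
\phi(X_t)+\sum_u\Delta\phi(u)L_u(t)\quad\mbox{is a martingale.}
\end{equation}
For $\phi=H(\cdot,w)$ we have $\Delta\phi=\pi-\one_w$, and so
\begin{equation}\label{LOCAL}
\E_zL_w(\tau_S)=C(z,S)+\E_zH(X_{\tau_S},w)-H(z,w).
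\end{equation}
By inclusion--exclusion, $\one[t<\tau_S]$ is a linear combination of
the indicators $\one[t<T_D]$ with $\emptyset\ne D\subseteq S$. The
Green function of the walk killed on $D$ is symmetric, so
\begin{equation}\label{SYM}
\E_zL_w(\tau_S)=\E_wL_z(\tau_S).
\end{equation}

For the walk from $z$, the variable $L_z(T_v)$ is exponential with mean
$\kappa(z,v)$. A {\it tour of size $\ell$ at $z$} is the walk from $z$
stopped when $L_z$ reaches $\ell$. It ends at $z$, and it misses a
vertex $v\ne z$ with probability $e^{-\ell/\kappa(z,v)}$. Its expected
local time at each vertex and its expected duration are equal to
$\ell$. The facts in this paragraph do not need reversibility.

The rest of this section is used only in Section \ref{BLOCKSEC}. The
Gaussian free field pinned at $z$ is the centered Gaussian vector
$\eta$ with $\eta_z=0$ and $\E(\eta_u-\eta_v)^2=\kappa(u,v)$. Put
$d=\sqrt\kappa$ and $g(S)=\E\max_{v\in S}\eta_v$, which does not depend
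on $z$. We use Gaussian concentration, the Sudakov--Fernique comparison
and Sudakov's minoration (see \cite{LT}), as well as three deeper
results.

\smallskip
(G1) (Talagrand \cite{Tal}.) There are sets $N_j\subseteq V$ with
$|N_j|\le2^{2^j}$ such that $\sum_{j\ge0}2^{j/2}d(v,N_j)\le Kg(V)$ for
all $v$.

\smallskip
(G2) (Meka \cite{Meka}.) For fixed $\eps$, the expected maximum of the
absolute values of finitely many given linear forms in independent
standard Gaussians can be approximated within a factor $1+\eps$ in
deterministic polynomial time. The forms $\eta_u-\eta_v$ ($u,v\in S$)
give $2g(S)$.

\smallskip
(G3) (The Ray--Knight theorem of \cite{EKMRS}, in the signed form that
follows from Lupu's work \cite{Lupu}; see \cite[Section 2.5]{LST}.) Let
$L$ be the local times of a tour of size $\ell$ at $z$. There is a
coupling with two free fields $\eta,\eta'$ pinned at $z$, where $\eta$
is independent of the tour, such that
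$|\eta'_v+\sqrt{2\ell}|=\sqrt{2L_v+\eta_v^2}$ for all $v$, and
$\eta'_v+\sqrt{2\ell}>0$ whenever $L_v>0$.
\smallskip

The next lemma is the argument of \cite{DLP,Zhai} in the form that we
need.

\begin{lemma}\label{THRESH}
Let $z\in S$, and suppose that $d(z,v)\le\rho$ for all $v\in S$. A tour
of size $\ell$ at $z$ satisfies, for $s\ge0$,
\begin{equation}\label{RAISE}
\Pr\bigl[\min_SL\le s^2\bigr]\le
2\Pr\bigl[\max_S\eta\ge\sqrt{2\ell}-2s-\rho\bigr],
\end{equation}
where $\eta$ is pinned at $z$. For every starting vertex $y$ and every
$\lambda>0$,
\begin{equation}\label{CONC}
\Pr_y\Bigl[\bigl|\sqrt{2L_z(\tau_S)}-g(S)\bigr|>(2\lambda+1)\rho\Bigr]
\le4e^{-\lambda^2/2}.
\end{equation}
\end{lemma}

\Proof Use (G3). Given a tour with $L_v\le s^2$ for some $v\in S$, we
have $|\eta_v|\le\rho$ with probability at least $1/2$, and then
$-\eta'_v\ge\sqrt{2\ell}-2s-\rho$. This gives (\ref{RAISE}). If the
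tour covers $S$, then $\max_S(-\eta')<\sqrt{2\ell}$. So for $y=z$,
Gaussian concentration shows that $\sqrt{2L_z(\tau_S)}$ exceeds
$g(S)+(\lambda+1)\rho$ with probability at most $2e^{-\lambda^2/2}$,
and is less than $g(S)-\lambda\rho$ with probability at most
$e^{-\lambda^2/2}$.

For general $y$, the upper deviation is bounded by restarting the walk
at $T_z$. For the lower deviation we may restart at $T_S$, so let
$y\in S$. Put an independent walk from $z$ to $y$ in front. This gives
a walk from $z$ and adds to $L_z$ an exponential variable of mean at
most $\rho^2$, which exceeds $\lambda^2\rho^2/2$ with probability at
most $e^{-\lambda^2/2}$. \proofend

\section{Proof of the step estimate}\label{STEPSEC}

We keep the notation of Section \ref{ALG}. For $z\in W$ and $w\in A$ we
have $f(z)\le r\le2R$ and $f(w)>r+\gamma R$. By (\ref{POT}),
(\ref{DILUTE}) and Lemma \ref{FORWARD},
\begin{equation}\label{GAP}
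\gamma f(w)/3\le H(w,z)\le\kappa(z,w)\le2f(w).
\end{equation}
We first show that a walk returning from $A$ to $W$ rarely skips
anything on the first part of its way.

\begin{lemma}\label{RETURN}
Let $z\in W$, $w\in A$ and $D\subseteq A\cap[k,w]$, and suppose that
$f\ge t>0$ on $D$. Then
\[
\Pr_w[T_z<\tau_D]\le\frac{72\,\delta f(w)}{\gamma t}.
\]
\end{lemma}

\Proof We may assume $D\ne\emptyset$. By (\ref{STAGE}) and (\ref{GAP}),
\[
16\delta R\ge H(y,z)\ge\Pr_y[T_D<T_z]\,\gamma R/3,
\]
so the walk from $y$ reaches $z$ before $D$ with probability at least
$1/2$. Hence $C(z,D)\le2C(y,D)\le2a(f(w))$. Also $H(u,w)\le a(f(w))$
for $u\in D$, by Lemma \ref{FORWARD}. Now (\ref{SYM}), (\ref{LOCAL})
and (\ref{DILUTE}) give
\[
\E_wL_z(\tau_D)=\E_zL_w(\tau_D)\le3a(f(w))\le24\delta f(w).
\]
If $T_z<\tau_D$, some $u\in D$ is unvisited at time $T_z$, and the
conditional mean of $L_z(\tau_D)$ is at least
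$\kappa(z,u)\ge\gamma t/3$. \proofend

For $z\in W$ and $u\in U\subseteq A$, define
\[
\nu_{z,U}(u)=C(z,U_{\ge u})-C(z,U_{>u}),\qquad
\Psi=\max_{z\in W}\ \max_{U\subseteq A}\
\sum_{u\in U}\frac{\nu_{z,U}(u)}{f(u)},
\]
where $U_{\ge u}$ and $U_{>u}$ are the elements of $U$ that are at
least $u$ and greater than $u$, respectively.

Call a stopping time $\rho$ {\it anchored} if $X_\rho\in W$ and,
whenever the walk is in $A$ at a time $t<\rho$, the past determines a
vertex of $W$ that must be visited during $[t,\rho]$. The time $\sigma$
is anchored: take the vertex of an unfinished counter. The hitting time
of a vertex of $W$ is anchored, and so is the end of a tour at such a
vertex. For anchored $\rho$ and any starting vertex, (\ref{GAP}) and
the strong Markov property give
\begin{equation}\label{REACH}
\Pr[\mbox{some $w\in A$ with $f(w)\ge t$ is visited by time }\rho]
\le\frac{3\,\E\rho}{\gamma t}.
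\end{equation}
Let $l$ be the largest vertex of $A$ visited by time $\rho$ (or 0), and
let $U^*$ be the set of vertices of $U$ not visited by then. Thus $U^*$
consists of $U_{>l}$ and of some vertices smaller than $l$, which we
call {\it holes}. The recursion (\ref{REC}) forgets the holes, and the
next lemma bounds what this costs.

\begin{lemma}\label{HOLES}
For anchored $\rho$, any starting vertex, $z\in W$ and $U\subseteq A$,
\[
\E\bigl[C(z,U^*)-C(z,U_{>l})\bigr]\le K\gamma\,\Psi\,\E\rho.
\]
\end{lemma}

\Proof For $j\ge0$ let $A_j=\{u\in A:2^jR\le f(u)<2^{j+1}R\}$,
$U_j=U\cap A_j$ and $U^{j}=\bigcup_{i>j}U_i$. The quantity
\[
\mathcal M(D\mid D')=C(z,D\cup D')-C(z,D')=\E_z(\tau_D-\tau_{D'})^+
\]
is increasing and subadditive in $D$ and decreasing in $D'$. Suppose
that $l\in A_j$. If $u_0$ is the first hole in $U_j$, then the holes in
$U_j$ lie in $U\cap[u_0,l]$, and
$\mathcal M(U\cap[u_0,l]\mid U_{>l})$ is the sum of $\nu_{z,U}$ over
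this set. As $U_{>l}\supseteq U^j$, we get
\begin{align}
C(z,U^*)-C(z,U_{>l})\le{}&\sum_{u\in U_j}\nu_{z,U}(u)\,
\one[u\le l,\ U_j\cap[k,u]\mbox{ has a hole}]\nonumber\\
&+\sum_{i<j}\mathcal M(U_i\mid U^j)\,\one[U_i\mbox{ has a hole}].
\label{SPLIT}
\end{align}

Fix $i\le j$ and $u\in A_j$. Consider the event that $l\in A_j$,
$l\ge u$, and $D=A_i\cap[k,u]$ is not covered by time $\rho$. On this
event the walk first enters $[u,p]$ before time $\rho$, at a vertex
$w\in A_j$. It then reaches the vertex of $W$ determined at that moment
before it covers $D$. By (\ref{REACH}) and Lemma \ref{RETURN}, the
probability of the event is at most
\[
\frac{3\,\E\rho}{\gamma2^jR}\,
\min\Bigl(1,\frac{144\,\delta\,2^{j-i}}{\gamma}\Bigr)
\le36\,\gamma\,\E\rho\,\frac{2^{-(j-i)/2}}{2^iR}.
\]
Here we used $\min(1,b)\le\sqrt b$ and $\delta=\gamma^5$. Apply this
with $i=j$ to the first sum in (\ref{SPLIT}), and with $u=\min A_j$ to
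the second. Summing over $j$, the expectation in the lemma is at most
\[
36\,\gamma\,\E\rho\,\Bigl(2\Psi+\sum_{e\ge1}2^{-e/2}\sum_{i\ge0}
\frac{\mathcal M(U_i\mid U^{i+e})}{2^iR}\Bigr).
\]

Fix $e$ and a residue class modulo $e+1$, and let $U'$ be the union of
the sets $U_i$ with $i$ in this class. For such $i$, the part of $U'$
beyond $A_i$ lies in $U^{i+e}$, so
$\mathcal M(U_i\mid U^{i+e})\le\sum_{u\in U_i}\nu_{z,U'}(u)$. Each
class therefore contributes at most $2\Psi$ to the sum over $i$. The
lemma follows, since $\sum_e(e+1)2^{-e/2}<\infty$. \proofend

The same lemma bounds $\Psi$ itself, however many scales there are.

\begin{lemma}\label{PSI}
We have $\Psi\le4$. Moreover, $|C(z,U)-C(k,U)|\le K\delta R/\gamma$ for
all $z\in W$ and $U\subseteq A$.
\end{lemma}

\Proof Take $z$ and $U$ attaining $\Psi$, and let $\rho$ be the end of
a tour of size $\ell$ at $z$. For small $\gamma$, Lemma \ref{HOLES}
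gives
\[
C(z,U)\le\ell+\E C(z,U^*)\le\ell+\Psi\ell/4+\E C(z,U_{>l}).
\]
On the other hand,
\[
C(z,U)-\E C(z,U_{>l})=\sum_{u\in U}\nu_{z,U}(u)\Pr[l\ge u]
\ge\sum_{u\in U}\nu_{z,U}(u)\bigl(1-e^{-\ell/\kappa(z,u)}\bigr).
\]
Divide by $\ell$, let $\ell\to0$ and use (\ref{GAP}). We get
$\Psi/2\le1+\Psi/4$, so $\Psi\le4$.

Now let $z$ and $U$ be arbitrary. Lemma \ref{FORWARD} and (\ref{STAGE})
give $H(k,z)\le16\delta R$, and $C(k,U)\le H(k,z)+C(z,U)$. For the
other direction, start at $k$ and take $\rho=T_z$. By (\ref{REACH}),
\[
C(k,U)\ge\E C(z,U_{>l})=C(z,U)-\sum_{u\in U}\nu_{z,U}(u)\Pr[l\ge u]
\ge C(z,U)-\frac{3\Psi H(k,z)}{\gamma}.
\]
\proofend

\noindent{\bf Proof of Proposition \ref{STEP}.} Start at $y$ and take
$\rho=\sigma$, so that $[k',p]=A_{>l}$. We have
\[
C(y,[k,p])=\E\max(\tau_{W^+},\tau_A),\qquad
\E[\sigma+C(X_\sigma,A^*)]=\E\max(\sigma,\tau_A).
\]
By (\ref{STAGE}) these two numbers differ by at most
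$21\gamma\,\E\sigma$. It remains to bound the mean of
$C(X_\sigma,A^*)-C(X_\sigma,A_{>l})$. This difference is nonnegative,
and it vanishes unless $l>0$. We use Lemma \ref{PSI} to replace
$X_\sigma$ by $k$, and then apply Lemma \ref{HOLES} and (\ref{REACH}).
The mean is at most
\[
\E\bigl[C(k,A^*)-C(k,A_{>l})\bigr]+\frac{K\delta R}{\gamma}\Pr[l>0]
\le K\Bigl(\gamma+\frac{\delta}{\gamma^2}\Bigr)\E\sigma
\le K\gamma\,\E\sigma.
\]
\proofend

\section{Proof of the block estimate}\label{BLOCKSEC}

We first reduce to the case $V=W$. No counter runs before $T_W$, so we
may assume $y\in W$. For $\phi(u)=\E_uT_W$ we have
$\Delta\phi=\pi-\pi'$, where $\pi'$ is a probability distribution with
support $W$. By (\ref{MART}), every integrable stopping time $\rho$
with $X_\rho\in W$ satisfies $\E_y\rho=\E_y\sum_w\pi'_wL_w(\rho)$. This
applies to $\tau_W$, $\max(\sigma,\tau_W)$ and $\min(\sigma,\tau_W)$.
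The walk watched on $W$ with the clock $\sum_w\pi'_wL_w$ is reversible
with stationary distribution $\pi'$, and has the same local times and
resistances on $W$. So we may pass to this walk. We may also multiply
all conductances by $\Gamma$, which divides all times and local times
by $\Gamma$.

Thus in this section $W=V$, $\Gamma=1$, and $C(z,V)\le1$ for all $z$.
Then $\kappa\le2$. By (\ref{LOCAL}) we have $\E_zL_z(\tau_V)\le2$, and
(\ref{CONC}) gives $g(V)\le K$.

We shall cover $V$ by boundedly many balls, each of which is covered
when the local time at its center is close to a known threshold. The
main work is to show that small errors in the thresholds do not matter,
especially for thresholds near zero. Fix $y$ and define a measure on
vectors $L\in[0,\infty)^V$ by
\[
\Q(\cdot)=\int_0^\infty\Pr_y[L(t)\in\cdot\,]\,dt.
\]
Put $|L|=\sum_v\pi_vL_v$. Since $|L(t)|=t$, we have $\Q(|L|\le T)=T$.
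Let
\[
\Omega_T=\{L:\ L_v>0\mbox{ for all }v,\ |L|+L_y\le T\},\qquad
D_s(L)=\{v:L_v\le s^2\}.
\]

Add a vertex $o$, join it to each $v$ by an edge of conductance
$\pi_v$, and join it to $y$ by one more edge of conductance 1. Let
$\psi$ be the free field of this network pinned at $o$. Its density is
proportional to
$\exp(-\frac12[\langle\psi,\Delta\psi\rangle+\sum_v\pi_v\psi_v^2
+\psi_y^2])$. Hence $\xi=\frac12(\sum_v\pi_v\psi_v+\psi_y)$ is normal
with variance $1/2$ and is independent of $(\psi_v-\xi)_{v\in V}$. The
new edges add at most 2 to the energy of a function with values in
$[0,1]$. As $\kappa\le2$, it follows that
\begin{equation}\label{COMPARE}
\kappa(u,v)/5\le\E(\psi_u-\psi_v)^2\le\kappa(u,v).
\end{equation}
Also $\E\psi_y^2\le1$, so $\E\psi_v^2\le K$ and
$\E\max_v|\psi_v-\xi|\le K$.

\begin{lemma}\label{ANTI}
For $S\subseteq V$, real numbers $b_v$ and $s>0$,
\[
\int_{\Omega_T}\Pr\Bigl[\bigl|\min_{v\in S}
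\bigl(\sqrt{2L_v+\psi_v^2}-b_v\bigr)\bigr|\le s\Bigr]\,\Q(dL)
\le2e^{T+2}s.
\]
\end{lemma}

\Proof Consider a tour of size 1 at $o$. With probability $e^{-2}$ it
makes exactly one excursion and starts it along the extra edge. This
excursion is the walk from $y$, which returns to $o$ at rate 1 per unit
of $|L|$ along the edges of conductance $\pi_v$, and at rate 1 per unit
of $L_y$ along the extra edge. So the law of the local times of the
tour on $V$ dominates $e^{-2-|L|-L_y}\Q(dL)$. When these are all
positive, (G3) identifies $\sqrt{2L_v+\psi_v^2}$ with
$\psi'_v+\sqrt2$, where $\psi'$ is a copy of $\psi$. The variable
$\min_S(\psi'_v+\sqrt2-b_v)$ has an independent summand distributed as
$\xi$, so its density is at most 1. \proofend

\begin{cor}\label{LARGE}
If $m_v\ge\beta>0$ for $v\in S$, and $0<\zeta\le1$, then
\[
\Q\bigl(\Omega_T,\ |\min_{v\in S}(L_v-m_v)|\le\zeta\bigr)
\le Ke^T\sqrt{\zeta/\beta}.
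\]
\end{cor}

\Proof Let $L$ be in this set and let $v$ attain the minimum. With
probability at least $c\sqrt\zeta$ we have $\psi_v^2\le\zeta$. Then the
event in Lemma \ref{ANTI} occurs for $b_u=\sqrt{2m_u}$ and
$s=3\zeta/\sqrt\beta$. \proofend

For thresholds near zero this argument gives only a constant bound, and
we need more. Call a set {\it $(s,J)$-small} if it is a union of at
most $J$ sets $S$, each having $d$-diameter at most $Js$ and
$g(S)\le Js$. Subsets of $(s,J)$-small sets are $(s,J)$-small.

\begin{lemma}\label{SMALL}
For all $T,\alpha>0$ there is an integer $J=J(T,\alpha)$ such that for
$0<s\le1$,
\[
\Q(\Omega_T,\ D_s\mbox{ is not $(s,J)$-small})\le\alpha.
\]
\end{lemma}

\Proof Fix an integer $q\ge2$ and put $\Lambda=4q^2$. We claim that if
$J$ is large in terms of $q$ and $D$ is not $(s,J)$-small, then with
probability at least $1/2$ the field $\psi$ takes $q$ values on $D$
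that are pairwise more than $2s$ apart.

Suppose that $D$ has $q$ points at mutual $d$-distances greater than
$\Lambda s$. By (\ref{COMPARE}), two given points among them have
values within $2s$ with probability at most $4/\Lambda$, and the claim
follows. Otherwise $D$ is a union of fewer than $q$ sets of radius at
most $\Lambda s$. If $J\ge2\Lambda$, one of them, say $S$ with center
$z\in S$, has $g(S)>Js$. By (\ref{COMPARE}),
$\E\max_S(\psi-\psi_z)>Js/\sqrt5$. Build $S$ from $\{z\}$ by adding
points one at a time. Each point increases the expected maximum by at
most $\Lambda s$. So for large $J$ we find $q$ subsets whose expected
maxima differ pairwise by at least $(4q+2)\Lambda s$. Each of these
maxima is within $2q\Lambda s$ of its mean, except with probability
$2e^{-2q^2}\le1/(2q)$. This proves the claim.

The event in the claim depends only on $\psi-\xi$. With probability at
least $1/4$ it holds together with $\max_v|\psi_v-\xi|\le K$. In that
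case $\min_D|\psi|\le s$ whenever $\xi$ falls in one of $q$ disjoint
intervals of length $2s$ inside $[-K-1,K+1]$. Hence
$\Pr[\min_D|\psi|\le s]\ge cqs$. For $D=D_s(L)$ this event implies
$\min_v\sqrt{2L_v+\psi_v^2}\le2s$. By Lemma \ref{ANTI}, the measure in
question is at most $Ke^T/q$. Take $q$ large. \proofend

When $D_s$ is small, we shall raise the local times on it by inserting
a few tours nearby. The places of insertion must not depend too
sensitively on $D_s$, and the next lemma provides for this.

\begin{lemma}\label{CENTERS}
For every $r>0$ there are probability distributions $\mu_v$ ($v\in V$)
on $V$ such that $\sum_z\mu_v(z)\kappa(v,z)\le15r$ for all $v$, and
$\sum_z\max_{v\in S}\mu_v(z)\le4$ for every set $S$ of
$\kappa$-diameter at most $r$.
\end{lemma}

\Proof Partition $V$ into the bands $\{v:jr\le\kappa(y,v)<(j+1)r\}$,
and fix one band. Among nonnegative functions $\omega$ supported on it,
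maximize
\[
\ln\det(\Delta+{\rm diag}\,\omega)-7r\sum_z\omega_z.
\]
The maximum is attained at some $\omega\ne0$. The matrix
$\mathcal G=(\Delta+{\rm diag}\,\omega)^{-1}$ is the Green function of
the walk killed at rate $\omega_z$ per unit of local time at $z$.
Differentiation shows that $\mathcal G(z,z)\le7r$ on the band, with
equality when $\omega_z>0$. For $v$ in the band, let $\mu_v$ be the law
of the vertex $Z$ where the walk from $v$ is killed.

The function $\phi(u)=\frac12(\kappa(v,u)+\kappa(y,v)-\kappa(y,u))$
satisfies $\phi(v)=0$ and $\Delta\phi=\one_y-\one_v$. By (\ref{MART}),
$\E_v\phi(Z)\le\mathcal G(v,v)$. Since $Z$ lies in the band,
\[
\E_v\kappa(v,Z)\le2\mathcal G(v,v)+r\le15r.
\]
Now $\mathcal G(v,v)$ is the resistance from $v$ to the cemetery, so
$7r=\mathcal G(Z,Z)\le\mathcal G(v,v)+\kappa(v,Z)$. Taking expectations
gives $\mathcal G(v,v)\ge2r$. If $u,v$ lie in the band and
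$\kappa(u,v)\le r$, then the walk from $u$ reaches $v$ before it is
killed with probability
\[
\frac{\mathcal G(u,v)}{\mathcal G(v,v)}\ge
1-\frac{\kappa(u,v)}{\mathcal G(v,v)}\ge\frac12.
\]
Hence $\mu_v\le2\mu_u$. Finally, $S$ meets at most two bands.
\proofend

\begin{lemma}\label{POSITIVE}
For all $T,\alpha>0$ there is $\beta=\beta(T,\alpha)\in(0,1)$ such that
$\Q(\Omega_T,\ \min_vL_v\le\beta)\le3\alpha$.
\end{lemma}

\Proof Insert an independent tour at $z$ into the walk at time $T_z$.
The result is again a walk from $y$, and all later times are shifted by
the duration of the tour. Repeating this, we see that if $Y$ is the sum
of the local times of independent tours at fixed vertices, then for
every $\Phi\ge0$
\begin{equation}\label{INSERT}
\int_{\{L>0\}}\E\,\Phi(L+Y)\,\Q(dL)\le\int_{\{L>0\}}\Phi(L)\,\Q(dL).
\end{equation}

Take $J$ from Lemma \ref{SMALL}. We choose $b$ large in terms of $J$,
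and then $\lambda$ large in terms of $J$ and $b$. For
$s=\lambda^{-j}$, $j\ge1$, put
\begin{align*}
E_s&=\{L\in\Omega_T:\ D_s\ne\emptyset,\ D_s\mbox{ is $(s,J)$-small},\
D_{\lambda s}\mbox{ is $(\lambda s,J)$-small}\},\\
F_s&=\{L:\ |L|\le T+1,\ s^2<\min_vL_v\le\lambda^2s^2,\
D_{\lambda s}\mbox{ is $(\lambda s,J)$-small}\}.
\end{align*}

Given $L\in E_s$, write $D_s=S_1\cup\dots\cup S_J$ as in the definition
of smallness, repeating sets if necessary, and pick $v_i\in S_i$. Use
Lemma \ref{CENTERS} with $r=s^2$ and sample $z_i$ from $\mu_{v_i}$,
independently. Let $Y$ be the sum of the local times of independent
tours of size $bs^2$ at $z_1,\dots,z_J$, and put $L'=L+Y$.

Except with probability $1/8$, we have $\kappa(v_i,z_i)\le120Js^2$ for
all $i$. Then the diameter of $S_i\cup\{z_i\}$ and
$g(S_i\cup\{z_i\})$ are at most $KJs$. For large $b$, (\ref{RAISE}) and
Markov's inequality show that $Y>s^2$ on all of $D_s$, except with a
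further probability $1/8$. Also $\E Y_{v_i}=\E|Y|=Jbs^2$. So for large
$\lambda$, except with probability $1/4$, the numbers $|Y|$ and
$Y_{v_i}$ are all at most $(\lambda^2-1)s^2\le1$. Thus, with
probability at least $1/2$,
\[
L'\in F_s\quad\mbox{and}\quad v_1,\dots,v_J\in D_{\lambda s}(L').
\]

For $L'\in F_s$ put
$\bar\mu_{L'}(z)=\max\{\mu_v(z):v\in D_{\lambda s}(L')\}$. By Sudakov's
minoration, a $(\lambda s,J)$-small set is a union of
$J'=J'(J,\lambda)$ sets of $d$-diameter at most $s$. Hence
$\sum_z\bar\mu_{L'}(z)\le4J'$. Using (\ref{INSERT}) for each fixed
choice of $z_1,\dots,z_J$, we obtain
\[
\frac12\Q(E_s)\le\sum_{z_1,\dots,z_J}\int_{\Omega_T}
\E\Bigl[\one_{F_s}(L')\prod_i\bar\mu_{L'}(z_i)\Bigr]\Q(dL)
\le(4J')^J\,\Q(F_s).
\]

The sets $F_s$ are disjoint and have total measure at most $T+1$. So
$\Q(E_s)\le\alpha$ for some
$j\le j_1=\lceil2(4J')^J(T+1)/\alpha\rceil$. By Lemma \ref{SMALL} at
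the scales $s$ and $\lambda s$, we then have
$\Q(\Omega_T,\ D_s\ne\emptyset)\le3\alpha$. Take
$\beta=\lambda^{-2j_1}$. \proofend

\noindent{\bf Proof of Proposition \ref{BLOCK}.} Let $\zeta>0$ be a
small rational, to be chosen in terms of $\theta$. We cut the chaining
(G1) at a bounded depth. A similar cut is used in \cite{DNOS} to
sparsify Gaussian suprema. Since $g(V)\le K$, every $v$ satisfies
$d(v,N_j)\le\zeta2^{-j/2}$ for some $j$ with
$1/\zeta\le j\le K/\zeta$. So $V$ can be covered by balls
$S_1,\dots,S_N$ with centers $z_1,\dots,z_N$, using for each such $j$
at most $2^{2^j}$ balls of radius $\zeta2^{-j/2}$. As $N$ is bounded in
terms of $\zeta$, exhaustive search finds such a cover in polynomial
time. By (G2) we can compute rationals $m_i\ge0$ within $\zeta$ of
$g(S_i)^2/2$.

Apply (\ref{CONC}) with $\lambda=2^{1+j/2}$ to each ball of radius
$\zeta2^{-j/2}$. Except with probability
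$4\sum_{j\ge1/\zeta}e^{-2^j}\le\zeta$, we get
\begin{equation}\label{GOODONE}
|L_{z_i}(\tau_{S_i})-m_i|\le K_1\zeta\qquad\mbox{for all }i,
\end{equation}
where $K_1\ge1$ is an absolute constant. Our counter rule has
$h=\zeta^3/N$ and $k_i=\lceil(m_i+2K_1\zeta)/h\rceil$. Since
$m_i\le K$, its size is bounded in terms of $\zeta$. The local time
$\ell_i$ at which counter $i$ finishes has mean $k_ih$ and variance
$k_ih^2\le Kh$. By Chebyshev's inequality, except with probability
$K\zeta$,
\begin{equation}\label{GOODTWO}
m_i+K_1\zeta<\ell_i<m_i+3K_1\zeta\qquad\mbox{for all }i.
\end{equation}

Let $\ell$ be large and $T=\ell^2+\ell$. By (\ref{RAISE}) and Markov's
inequality, except with probability $K/\sqrt\ell$, the tour of size
$\ell$ at $y$ lasts at most $\ell^2$ and gives every vertex a local
time exceeding $\max_im_i+3K_1\zeta$. So the event $\mathcal E$ that
(\ref{GOODONE}) and (\ref{GOODTWO}) hold and $\sigma+L_y(\sigma)\le T$
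has probability at least $1-K\zeta-K/\sqrt\ell$. This is true for every
starting vertex. Taking $\ell$ constant and restarting the walk, we see
that $\sigma$ has a uniform exponential tail. So does $\tau_V$, and
hence $\E(\sigma-\tau_V)^2\le K$.

On $\mathcal E$ we have $\tau_V\le\sigma$, and every
$t\in(\tau_V,\sigma)$ satisfies $L(t)\in\Omega_T$ and
\[
\bigl|\min_i(L_{z_i}(t)-m_i)\bigr|\le3K_1\zeta.
\]
Let $\beta=\beta(T,\alpha)$ and assume $3K_1\zeta\le\beta/2$. If the
minimum is attained at an index with $m_i<\beta/2$, then
$\min_vL_v(t)\le\beta$, and Lemma \ref{POSITIVE} applies. Otherwise it
equals the minimum over the indices with $m_i\ge\beta/2$, and Corollary
\ref{LARGE} applies. (If a center is repeated, keep its largest $m_i$.)
Using the Cauchy--Schwarz inequality off $\mathcal E$, we conclude that
\[
\E_y|\sigma-\tau_V|\le3\alpha+Ke^T\sqrt{\zeta/\beta}
+K\bigl(\zeta+\ell^{-1/2}\bigr)^{1/2}.
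\]
Choose first $\alpha$ and $\ell$, and then $\zeta$, to make this at
most $\theta$. \proofend

\section{Chains that are not reversible}\label{NONREV}

Here we prove Theorem \ref{DIRECTED}. Identity (\ref{POT}) is no longer
available, but a suitable subset of the states can still be ordered.
Call a pair $u\ne v$ {\it balanced} if both $H(u,v)$ and $H(v,u)$ are
at least $\kappa(u,v)/3$. For each $v$, let $v'$ be a state farthest
from $v$ in the metric $\kappa$ among those forming a balanced pair
with $v$. If there is none, let $v'=v$. Put $r(v)=\kappa(v,v')$.

Scan the states in order of decreasing $r$, and put $v$ into a set $N$
unless $\kappa(z,v)\le3r(z)$ for some $z$ already in $N$. Then every
$v$ has a representative $z(v)\in N$ with $\kappa(z(v),v)\le3r(z(v))$,
and
\begin{equation}\label{SEP}
\kappa(s,z)>3\max(r(s),r(z))\qquad\mbox{for distinct }s,z\in N.
\end{equation}
In particular no pair in $N$ is balanced. Say that $s$ precedes $z$ if
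$H(s,z)<\kappa(s,z)/3$. This is a linear order on $N$, because the sum
of the hitting times around a triangle is at least each of its three
commute times.

\smallskip
\noindent{\bf Algorithm.} Put $s_0=x$ and scan $N$ in this order. When
$s_1,\dots,s_{j-1}$ have been selected, select the current state $z$ as
$s_j$ if $\sum_{1\le i<j}c_i/\kappa(s_i,z)<1/6$, and in that case put
$c_j=H(s_{j-1},s_j)+r(s_j)$. Output $M(x)=\sum_jc_j$.
\smallskip

\noindent{\bf Proof of the lower bound.} Divide the walk into stages.
Stage $j$ goes from $s_{j-1}$ to $s_j$, on to $s_j'$ and back to $s_j$,
so its expected length is $c_j$. For $1\le i<j$, the order and
(\ref{SEP}) show that both $H(s_j,s_i)$ and $H(s_j',s_i)$ are at least
$\kappa(s_i,s_j)/3$. Stage $i$ ends at $s_i$, so it visits
$\{s_j,s_j'\}$ with probability at most $3c_i/\kappa(s_i,s_j)$. Hence
with probability at least $1/2$ no earlier stage visits $s_j$ or
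$s_j'$. In that case the part of stage $j$ until both have been visited
comes before $\tau_V$. Its expected length is at least
$\max(H(s_{j-1},s_j),r(s_j)/3)\ge c_j/4$. Summing over $j$ gives
$C(x)\ge M(x)/8$. \proofend

\noindent{\bf Proof of the upper bound.} Divide the walk differently.
Assign each state $v$ to the last $s_j$ that does not come after
$z(v)$. In stage $j$, go from $s_{j-1}$ to $s_j$ and make a tour of
size $12c_j\ln n$ there. Then commute from $s_j$ to each state assigned
to $s_j$ that is still unvisited. After the last stage all states have
been visited.

Let $v$ be assigned to $s_j$, with $v\notin\{s_1,\dots,s_j\}$, and
write $z=z(v)$. We claim that
\[
\sum_{i\le j}\frac{c_i}{\kappa(s_i,v)}\ge\frac1{12}
\qquad\mbox{and}\qquad\kappa(s_j,v)\le21M(x).
\]
If $z=s_j$, both follow from $\kappa(s_j,v)\le3c_j$. Otherwise $z$ was
rejected, and $\kappa(s_i,v)\le2\kappa(s_i,z)$ by (\ref{SEP}). This
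gives the first claim. The rejection also implies
$\kappa(s_i,z)\le6M(x)$ for some $i\le j$, and so
\[
\kappa(s_j,v)\le2\kappa(s_j,z)\le3H(z,s_j)
\le3\bigl(H(z,s_i)+H(s_i,s_j)\bigr)\le21M(x).
\]
By the first claim, the first $j$ tours all miss $v$ with probability
at most $1/n$. By the second, the commutes take total expected time at
most $21M(x)$. The rest takes at most $(1+12\ln n)M(x)$. \proofend

\section{The sharpness of the theorems}\label{SHARP}

Theorem \ref{MAIN} cannot hold with $\eps=0$ unless all problems in
\#P can be solved in polynomial time \cite{Agh}. Both bounds of Theorem
\ref{DIRECTED} are attained up to a constant factor. For the directed
cycle and for the complete graph, $N$ is a single state and
$M(x)=\Theta(n)$, while $C(x)$ is $n-1$ in the first case and
$\Theta(n\ln n)$ in the second.

The best one could hope for is a single algorithm for all irreducible
chains, polynomial in both the input length and $1/\eps$. We fall short
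of this in two ways. The exponent of our running time grows very
quickly as $\eps\to0$, because of Proposition \ref{BLOCK}. Without
reversibility we obtain only the logarithmic factor of Theorem
\ref{DIRECTED}. We also add nothing to the bound $B=O(C)$ of \cite{DLP}
for the blanket time.

\begin{thebibliography}{99}

\bibitem{Agh}
R.~Aghazadeh, How hard is it to compute cover time?, arXiv:2610.38998.

\bibitem{AF}
D.~J.~Aldous and J.~A.~Fill, {\it Reversible Markov Chains and Random
Walks on Graphs}, unfinished monograph.

\bibitem{CF}
E.~Chlamtac and U.~Feige, Improved approximation of the minimum cover
time, {\it Theoret. Comput. Sci.} {\bf 341} (2005), 22--38.

\bibitem{CTW}
D.~Coppersmith, P.~Tetali and P.~Winkler, Collisions among random walks
on a graph, {\it SIAM J. Discrete Math.} {\bf 6} (1993), 363--374.

\bibitem{DNOS}
A.~De, S.~Nadimpalli, R.~O'Donnell and R.~A.~Servedio, Sparsifying
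suprema of Gaussian processes, preprint (2024).

\bibitem{Ding}
J.~Ding, Asymptotics of cover times via Gaussian free fields:
bounded-degree graphs and general trees, {\it Ann. Probab.} {\bf 42}
(2014), 464--496.

\bibitem{DLP}
J.~Ding, J.~R.~Lee and Y.~Peres, Cover times, blanket times, and
majorizing measures, {\it Ann. of Math.} {\bf 175} (2012), 1409--1471.

\bibitem{EKMRS}
N.~Eisenbaum, H.~Kaspi, M.~B.~Marcus, J.~Rosen and Z.~Shi, A
Ray--Knight theorem for symmetric Markov processes, {\it Ann. Probab.}
{\bf 28} (2000), 1781--1796.

\bibitem{FR}
U.~Feige and Y.~Rabinovich, Deterministic approximation of the cover
time, {\it Random Structures Algorithms} {\bf 23} (2003), 1--22.

\bibitem{FZ}
U.~Feige and O.~Zeitouni, Deterministic approximation for the cover
time of trees, arXiv:0909.2005.

\bibitem{KKLV}
J.~Kahn, J.~H.~Kim, L.~Lov\'asz and V.~H.~Vu, The cover time, the
blanket time, and the Matthews bound, {\it Proc. 41st FOCS} (2000);
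arXiv:math/0005121.

\bibitem{LT}
M.~Ledoux and M.~Talagrand, {\it Probability in Banach Spaces},
Springer, 1991.

\bibitem{Lupu}
T.~Lupu, From loop clusters and random interlacements to the free
field, {\it Ann. Probab.} {\bf 44} (2016), 2117--2146.

\bibitem{LST}
T.~Lupu, C.~Sabot and P.~Tarr\`es, Inverting the coupling of the signed
Gaussian free field with a loop-soup, {\it Electron. J. Probab.}
{\bf 24} (2019); arXiv:1701.01092.

\bibitem{Mat}
P.~Matthews, Covering problems for Brownian motion on spheres,
{\it Ann. Probab.} {\bf 16} (1988), 189--199.

\bibitem{Meka}
R.~Meka, A polynomial time approximation scheme for computing the
supremum of Gaussian processes, {\it Ann. Appl. Probab.} {\bf 25}
(2015), 465--476.

\bibitem{Tal}
M.~Talagrand, {\it The Generic Chaining}, Springer, 2005.

\bibitem{Zhai}
A.~Zhai, Exponential concentration of cover times, {\it Electron. J.
Probab.} {\bf 23} (2018).

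\end{thebibliography}
\end{document}
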